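# A finite $p$-adic cohomology for all overconvergent isocrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be any field of characteristic $p>0$. Without a Frobenius structure, the rigid cohomology of an overconvergent isocrystal can have infinite dimension. By applying an exact functor to de Rham complexes, we obtain a cohomology with compact support for realizable $k$-varieties which is finite dimensional for every overconvergent isocrystal. It agrees with rigid cohomology, after extension of scalars, whenever the latter is finite dimensional.

**Contents.** Introduction · Notation · 1. Asymptotic hulls of Fréchet spaces · 2. Finiteness over the affine space · 3. Cohomological formalism over realizable varieties · 4. The Euler–Poincaré formula over curves

## Introduction

Fix a complete discrete valuation ring $\mathcal V$ whose fraction field $K$ has characteristic $0$ and whose residue field $k$ has characteristic $p>0$. The local systems of rigid cohomology are Berthelot's overconvergent isocrystals. Their cohomology need not be finite dimensional. This already happens on $\mathbb G_m$ for the Kummer isocrystal $d+\alpha\,dx/x$, when $\alpha\in\mathbb Z_p$ is a $p$-adic Liouville number.

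The known finiteness theorems for open varieties therefore restrict the coefficients.

- Berthelot [Be97] treated the constant coefficient, and Kedlaya [Ke06] treated isocrystals with a Frobenius structure.
- On curves, Crew [Cr] and Christol–Mebkhout [CM3, CM4] impose conditions on the local monodromy or on its exponents. Poineau–Pulita [PP] give necessary and sufficient boundary conditions.
- Caro–Tsuzuki [CT] constructed the six operations in the presence of a Frobenius structure. Caro [Ca] constructed them without one and over any $k$, but his categories cannot contain every overconvergent isocrystal, as he points out.
- Qin's recent formalism [Q] does contain them all. Its finiteness theorem for open varieties again uses Frobenius.

In this paper we keep all the coefficients and modify the cohomology. We construct a field $\mathbb K\supset K$ and $\mathbb K$-vector spaces $\mathbf H^i_c(X,E)$, for every realizable $k$-variety $X$ and **every** overconvergent isocrystal $E$ on $X$. They have the following properties (Theorems 3.3.1 and 4.3.1).

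1. They are finite dimensional, and zero unless $0\le i\le 2\dim X$.
2. There is a natural map $H^i_{\mathrm{rig},c}(X,E)\otimes_K\mathbb K\to\mathbf H^i_c(X,E)$. It is bijective whenever rigid cohomology is finite dimensional.
3. They have long exact sequences in $E$. They satisfy excision and the Künneth formula, and commute with extension of $K$.
4. Poincaré duality holds on smooth affine varieties.
5. On curves, the Grothendieck–Ogg–Shafarevich formula holds with no condition on the exponents.

Dividing rigid cohomology by the closure of zero would not give such a theory (4.3.3). Our construction depends on the choice of an ultrafilter, and for Liouville exponents the individual Betti numbers can depend on it (4.3.2). We treat cohomology over a point and do not construct the relative six operations.

The paper is organized as follows. The first chapter attaches to a Fréchet $K$-space $F$ a Banach $\mathbb K$-space $F^\natural$. It consists of the sequences of exponential growth modulo those of superexponential decay. Such quotients are due to Robinson [LR] and Colombeau [Co]. We show that this functor is exact, and that duality and the Künneth formula follow from finiteness.

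The second chapter contains the main argument. For each $m$, an identity in the Weyl algebra in $d$ variables turns $N$ independent cohomology classes into $Nm^d$ independent forms. Overconvergence confines these forms, up to a very small error, to a space of dimension $O(m^d)$, and this bounds $N$. Counting of this kind goes back to Bernstein [Ber]. We use neither alterations nor the local monodromy theorem. The resulting bound is explicit and linear in the rank, like the $\ell$-adic bounds of Hu–Teyssier [HT].

The third chapter passes to all realizable varieties by means of Kedlaya's étale covers of affine spaces. The last chapter computes the Euler characteristic on curves, using Robba's generalized index as developed in [CM3].

## Notation

We normalize $|p|=1/p$. A *variety* is a realizable $k$-scheme of finite type, that is, one admitting an immersion into a proper smooth formal $\mathcal V$-scheme. Quasi-projective schemes are examples. An *isocrystal* is an overconvergent isocrystal over $K$.

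We fix a non-principal ultrafilter $\mathcal U$ on the positive integers. "Almost all $n$" and "$\lim$" refer to $\mathcal U$.

Fréchet spaces are over $K$. Their topology is given by ultrametric seminorms $|\cdot|_1\le|\cdot|_2\le\cdots$, which may be chosen with values in $|K|$. For a linear map $f$, we write $|f|_{l,j}\in[0,\infty]$ for its norm from $|\cdot|_l$ to $|\cdot|_j$. Complexes of Fréchet spaces are bounded below and have continuous differentials. Their cohomology is always the algebraic one.

A linear map is *Fredholm* if its kernel and cokernel are finite dimensional, and then $\operatorname{ind}=\dim\ker-\dim\operatorname{coker}$. We use the open mapping theorem, the Hahn–Banach theorem over $K$, and the Fredholm theory of compact operators; see [Sch].

## 1. Asymptotic hulls of Fréchet spaces

### 1.1 Construction and exactness

**Definition 1.1.1.** For a sequence $z=(z_n)$ in a Fréchet space $F$, put
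$$\|z\|:=\sup_j\ \lim |z_n|_j^{1/n}.$$
The *hull* of $F$ is $F^\natural:=\{\|z\|<\infty\}/\{\|z\|=0\}$. We set $\mathbb K:=K^\natural$.

Constants disappear under $n$-th roots. Hence $\|\cdot\|$ depends only on the topology of $F$, and continuous linear maps induce maps of norm $\le1$.

The function $\|\cdot\|$ is multiplicative on $\mathbb K$, and a nonzero element is inverted termwise for almost all $n$. So $\mathbb K$ is a non-archimedean valued field. Its value group is $\mathbb R_{>0}$. Constant sequences give maps $K\to\mathbb K$ and $F\to F^\natural$. If $F$ is finite dimensional, then $F^\natural=F\otimes_K\mathbb K$.

**1.1.2 (Diagonalization).** Suppose that for each $j$ a statement $P(j,n)$ holds for almost all $n$. Let $j(n)$ be the largest $j\le n$ for which it holds. Then $j(n)$ is defined for almost all $n$, and $\lim j(n)=\infty$.

For example, suppose that for each $j$ we have $|z^{(j)}_n|_j\le c_j^n$ for almost all $n$, where $c_j\to c$. Then the diagonal sequence $z_n=z_n^{(j(n))}$ satisfies $\|z\|\le c$.

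**Proposition 1.1.3.**

1. *The field $\mathbb K$ and the spaces $F^\natural$ are complete.*
2. *The functor $\natural$ is exact. In particular, it sends continuous quasi-isomorphisms to quasi-isomorphisms.*
3. *If $C$ is a complex with $H^i(C)$ and $H^{i+1}(C)$ finite dimensional, then $H^i(C)\otimes_K\mathbb K\xrightarrow{\sim}H^i(C^\natural)$.*

*Proof.* 1) Let $\|z^{(l)}\|<2^{-l}$ for $l\geq 1$. For each $j$ and almost all $n$, we have $|z^{(l)}_n|_j\le2^{-ln}$ for all $l\le j$. Diagonalize, and put $z_n=\sum_{l\le j(n)}z_n^{(l)}$. Then $\|z-\sum_{l<m}z^{(l)}\|\le2^{-m}$ for every $m$.

2) Let $0\to F_1\to F_2\to F_3\to0$ be exact. By the open mapping theorem we may use the induced seminorms on $F_1$ and the quotient seminorms on $F_3$. Then $F_1^\natural\to F_2^\natural$ is isometric.

Let $y$ be a sequence in $F_3$ with $\|y\|<\infty$. For each $j$ and almost all $n$, the element $y_n$ has a lift of $j$-th seminorm at most $(\|y\|+1/j)^n$. Diagonalization gives a lift $z$ of the sequence $y$ with $\|z\|\le\|y\|$. This proves surjectivity, and the case $\|y\|=0$ proves exactness in the middle.

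An acyclic complex breaks into short exact sequences of Fréchet spaces. Applying this to a cone gives the last assertion.

3) A continuous image of finite codimension is closed. So the coboundaries in degrees $i$ and $i+1$ are closed, and we apply 2). ∎

### 1.2 Finite complexes, tensor products and duality

**Notation 1.2.1.** Let $F'$ be the continuous dual of $F$, and let $|\varphi|_j\in[0,\infty]$ be the norm of $\varphi\in F'$ with respect to $|\cdot|_j$. For a sequence in $F'$, put
$$\|\varphi\|:=\inf_j\ \lim|\varphi_n|_j^{1/n}.$$
We denote by $F'^\natural$ the separated completion of $\{\|\varphi\|<\infty\}$. Evaluation gives a pairing $F'^\natural\times F^\natural\to\mathbb K$.

A sequence $f=(f_n)$ of continuous linear maps $F\to G$ is *moderate* if
$$\|f\|:=\sup_j\ \inf_l\ \lim|f_n|_{l,j}^{1/n}<\infty .$$
This seminorm is submultiplicative. A moderate sequence induces maps $F^\natural\to G^\natural$, $G'^\natural\to F'^\natural$ and $(F\widehat\otimes D)^\natural\to(G\widehat\otimes D)^\natural$, all of norm $\le\|f\|$. Here $D$ is any Fréchet space, and completed tensor products carry the seminorms $|\cdot|_j\otimes|\cdot|_j$.

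**Lemma 1.2.2.** *Let $(Q^i)$ be Fréchet spaces and $\delta:Q^i\to Q^{i+1}$ moderate sequences with $\|\delta\circ\delta\|=0$. If $Q^\natural$ is acyclic, then so are $Q'^\natural$ and $(Q\widehat\otimes D)^\natural$, for every Fréchet space $D$.*

*Proof.* a) Fix $i$. By the open mapping theorem over $\mathbb K$, there is $A_0\ge1$ such that each cocycle $w$ of degree $i$ or $i+1$ has a primitive of norm $\le A_0\|w\|$. Hence an element $z\in (Q^i)^\natural$ with $\|z\|\le1$ and $\|\delta z\|\le\varepsilon\le 1$ can be written
$$z=\delta y+z_1,\qquad \|y\|\le A_0^2,\quad\|z_1\|\le A_0\varepsilon .$$
Put $A=2A_0^2$. We claim:

> $(*)$ For every $j$ and $\varepsilon\in(0,1]$ there is $l\ge j$ such that the following holds for almost all $n$. For every $z\in Q^i$ with $|z|_l\le1$ and $|\delta_nz|_l\le\varepsilon^n$, there is $y$ with $|y|_j\le A^n$ and $|z-\delta_ny|_j\le(A\varepsilon)^n$.

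Suppose this fails for some $j$ and $\varepsilon$. Then each $l$ yields a counterexample for almost all $n$. Diagonalizing in $l$ gives a sequence $z$ of counterexamples with $\|z\|\le1$ and $\|\delta z\|\le\varepsilon$. This contradicts the decomposition above.

b) Let $w$ be a cocycle of $(Q^i\widehat\otimes D)^\natural$ with $\|w\|<1$. Fix $j$, and take $l$ from $(*)$ with $\varepsilon=1/j$. For almost all $n$ we have $|w_n|_l\le1$ and $|\delta_nw_n|_l\le\varepsilon^n$.

After an arbitrarily small modification, $w_n$ is a finite sum $\sum z_t\otimes e_t$. We may take the $e_t$ orthogonal for $|\cdot|_j$, each of seminorm $0$ or $1$. Applying $(*)$ to those $z_t$ with $|e_t|_j=1$, we get $y_n$ such that
$$|y_n|_j\le A^n,\qquad |w_n-\delta_ny_n|_j\le(A/j)^n .$$
Diagonalizing in $j$ gives a primitive of $w$.

c) Let $\varphi\in(Q^i)'^\natural$ be a cocycle with $\|\varphi\|<1$, and put $\varepsilon=1/2A$. Choose a sequence $\psi$ with $\|\varphi-\psi\|<1/2$ and $\|\psi\circ\delta\|<\varepsilon$. For some $j$ and almost all $n$, we have $|\psi_n|_j\le1$ and $|\psi_n\delta_n|_j\le\varepsilon^n$. By $(*)$ and homogeneity,
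$$|\psi_n(z)|\le p\,\max\big(2^{-n}|z|_l,\ A^n|\delta_nz|_l\big)\qquad(z\in Q^i).$$
By Hahn–Banach, the form $(z,\delta_nz)\mapsto\psi_n(z)$ extends to $Q^i\oplus Q^{i+1}$ with the same bound. Its second component $g$ satisfies $\|g\|\le A$ and $\|\varphi-g\circ\delta\|\le1/2$. Rescaling and iterating, we conclude by completeness that $\varphi$ is a coboundary. ∎

**Definition 1.2.3.** A complex $C$ of Fréchet spaces is *finite* if $\bigoplus_iH^i(C^\natural)$ is finite dimensional over $\mathbb K$.

**Proposition 1.2.4.** *Let $C$ be a finite complex. The pairings $H^{-i}(C'^\natural)\times H^i(C^\natural)\to\mathbb K$ are perfect. For any complex $D$ of Fréchet spaces, the natural map*
$$H^*(C^\natural)\otimes_{\mathbb K}H^*(D^\natural)\to H^*\big((C\widehat\otimes D)^\natural\big)$$
*is bijective.*

*Proof.* Choose cocycles representing a basis of $H^*(C^\natural)$. They define a moderate sequence $H\to C$, where $H$ is a finite dimensional graded $K$-space with zero differential. Its cone satisfies the hypotheses of 1.2.2.

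Hence $C'^\natural\to H'\otimes_K\mathbb K$ is a quasi-isomorphism. So is $H\otimes_KD^\natural\to(C\widehat\otimes D)^\natural$ when $D$ is a single space. The case of a complex $D$ follows, because the double complexes involved are bounded below in both directions. ∎

## 2. Finiteness over the affine space

### 2.1 A homotopy in the Weyl algebra

**Notation 2.1.1.** Consider the Weyl algebra over $K$ in $x_1,\dots,x_d$, and write $\partial^{[l]}=\partial^l/l!$. For $m\ge1$, let $W_m$ be the $\mathcal V$-span of the $x^a\partial^{[l]}$ with all $a_\nu,l_\nu\le m$. Then $W_mW_m\subset W_{2m}$.

Put $I_m=\{0,\dots,m-1\}^d$ and $\mu=\operatorname{lcm}(1,\dots,m)$, so that $|\mu|^{-1}\le m$. For a module $M$ over the Weyl algebra, let $(\Omega^\bullet(M),\nabla)$ be its de Rham complex.

**Lemma 2.1.2.** *For $a,a'\in I_m$ there are $K$-linear endomorphisms $u_a$, $v_a$, $h_{aa'}$ of $\Omega^\bullet(M)$, of degrees $0,0,-1$, such that*
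$$v_au_{a'}=[a=a']\,\mathrm{id}+\nabla h_{aa'}+h_{aa'}\nabla. \tag{2.1.2.1}$$
*They are given by matrices with entries in $\mu^{-d}W_m$, $W_m$ and $\mu^{-d}W_{2m}$ respectively. Here $[a=a']$ is the Kronecker symbol.*

*Proof.* 1) Suppose $d=1$, and put $\Delta=m\partial^{[m]}$. Superscripts indicate the degree of forms. Set $u_a^0=x^a$, and define $v_a^0,v_a^1$ by
$$\sum_at^av_a^0=\sum_{l<m}(t-x)^l\partial^{[l]},\qquad \sum_at^av_a^1=(t-x)^{m-1}.$$
Multiplying the first sum on the left by $\partial$ gives a telescoping sum, whence $\partial v_a^0=v_a^1\Delta$. By Taylor's formula, $v_a^0$ extracts the coefficient of $x^a$ from a polynomial of degree $<m$.

The operators $\Delta u^0_{a'}$ and $v_a^0u_{a'}^0-[a=a']$ therefore kill the polynomial $1$, so they are divisible on the right by $\partial$. Define $u^1_{a'}$ and $h_{aa'}$ by
$$\Delta u^0_{a'}=u^1_{a'}\partial,\qquad v_a^0u_{a'}^0=[a=a']+h_{aa'}\partial .$$
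Both operators have order $\le m$, and $\partial^{[l]}=l^{-1}\partial^{[l-1]}\partial$. So the division only introduces the denominator $\mu$. Finally,
$$v_a^1u_{a'}^1\partial=v_a^1\Delta u^0_{a'}=\partial v_a^0u_{a'}^0=([a=a']+\partial h_{aa'})\partial .$$
The Weyl algebra is a domain, so we may cancel $\partial$. This proves (2.1.2.1).

2) In general, let $u_a$ and $v_a$ be the products of the maps just constructed in each variable. In the $\nu$-th variable we use the superscript $1$ on forms containing $dx_\nu$, and $0$ on the others.

Operators in different variables commute. So $v_au_{a'}=f_1\cdots f_d$, where $f_\nu$ is a chain map homotopic to the scalar $c_\nu=[a_\nu=a'_\nu]$. The identity
$$f_1\cdots f_d-c_1\cdots c_d=\sum_\nu c_1\cdots c_{\nu-1}(f_\nu-c_\nu)f_{\nu+1}\cdots f_d$$
gives a homotopy with entries in $\mu^{-d}W_{2m}$. ∎

### 2.2 The dimension count

**2.2.1.** Let $d\geq 1$. For $s\ge0$, let $T_s$ be the ring of functions on the closed polydisc of radius $e^s$, with its Gauss norm $|\cdot|_s$. Let $\mathcal H$ be the space of series $\sum_{\alpha\in\mathbb N^d}c_\alpha x^{-\alpha-1}$ such that
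$$\Big|\sum c_\alpha x^{-\alpha-1}\Big|_s:=\sup_\alpha|c_\alpha|e^{-s|\alpha|}$$
is finite for all $s>0$. It is a Fréchet space, and its norms increase as $s$ decreases. The $\partial^{[l]}$ act on $\mathcal H$ with norm $\le1$. A function $g$ acts by multiplication, followed by deletion of the monomials having a nonnegative exponent. This action has $s$-norm $\le|g|_s$.

Consider an integrable connection on $T_{s_0}^r$, where $s_0>0$. Let $G_l$ be the matrix of $\partial^{[l]}$ on the standard basis. We assume that the connection is *convergent*: for each $\eta>0$, the numbers $|G_l|_0\,e^{-\eta|l|}$ are bounded. The connection makes $M:=\mathcal H^r$ a module over the Weyl algebra.

**Lemma 2.2.2.** *There is $b\ge1$ such that, for all small $s>0$,*
$$|G_l|_s\le C_s\,e^{(b-1)s|l|}\qquad(l\in\mathbb N^d), \tag{2.2.2.1}$$
*for some constants $C_s$. For any such $b$, each element of $W_m$ acts on $(M,|\cdot|_s)$ with norm $\le C_se^{dbsm}$.*

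*Proof.* The connection is bounded for $|\cdot|_{s_0}$, and $|l!|\ge p^{-|l|}$. So $|G_l|_{s_0}\le e^{c|l|}$ for some $c>0$. Gauss norms are logarithmically convex in $s$, which gives
$$|G_l|_s\le|G_l|_0^{1-s/s_0}\,|G_l|_{s_0}^{s/s_0}.$$
Using convergence with $\eta=s$, we see that $b=2+c/s_0$ works. The second assertion follows from the Leibniz rule. ∎

**Theorem 2.2.3.** *For any $b\ge 1$ satisfying (2.2.2.1),*
$$\dim_{\mathbb K}H^i\big(\Omega^\bullet(M)^\natural\big)\le r\binom di\frac{(db)^d}{d!}.$$

*Proof.* Let $N$ be an integer exceeding the right-hand side. Let $z_1,\dots,z_N$ be cocycles of degree $i$, scaled so that $\|z_t\|<1$. We show that their classes are linearly dependent.

1) *Choice of parameters.* Choose $\beta>db$ with $r\binom di\beta^d/d!<N$. Fix a large integer $j$ and put $s=s_0/j$. Choose an integer $\kappa$, and then $\sigma\in(0,s)$, such that
$$\kappa(\beta-db)s\ge j+2,\qquad\kappa(\beta+db)\sigma\le1 .$$
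For almost all $n$ we have $|z_{t,n}|_\sigma\le1$ and $|\nabla z_{t,n}|_\sigma\le e^{-(j+1)n}$ for every $t$. Take such an $n$, sufficiently large, and apply 2.1.2 with $m=\kappa n$. Below, $C$ denotes constants independent of $n$.

2) *Counting.* Consider the forms
$$w=\sum_{a'\in I_m}\sum_{t=1}^N\lambda_{a',t}\,u_{a'}z_{t,n},\qquad\lambda_{a',t}\in K .$$
We require all coefficients of $w$ of index $|\alpha|<\beta m$ to vanish. This imposes $\big(r\binom di\beta^d/d!+o(1)\big)m^d$ linear conditions on $Nm^d$ unknowns. So there is a solution with $\max|\lambda_{a',t}|=1$. Choose $a\in I_m$ with $\max_t|\lambda_{a,t}|=1$.

3) *Estimates.* By 2.2.2, we have $|w|_\sigma\le Cm^de^{db\sigma m}$. The vanishing of the low coefficients gives $|w|_s\le e^{-(s-\sigma)\beta m}|w|_\sigma$. Therefore
$$|v_aw|_s\le Cm^d\exp\big(-m(\beta-db)s+m(\beta+db)\sigma\big)\le Cm^de^{-(j+1)n}\le e^{-jn}.$$
Since $2db\sigma\kappa<1$, each $h_{aa'}$ has $\sigma$-norm at most $Cm^de^{2db\sigma m}\le e^n$.

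4) *The relation.* Put $y_n=-\sum_{a',t}\lambda_{a',t}h_{aa'}z_{t,n}$. By (2.1.2.1),
$$\sum_t\lambda_{a,t}z_{t,n}-\nabla y_n=v_aw-\sum_{a',t}\lambda_{a',t}\,h_{aa'}\nabla z_{t,n}.$$
Recall that $|\cdot|_s\le|\cdot|_\sigma$. For each large $j$ and almost all $n$, we have thus found scalars $\lambda_{t,n}$ and a form $y_n$ with
$$\max_t|\lambda_{t,n}|=1,\qquad|y_n|_{s_0/j}\le e^n,\qquad\Big|\sum_t\lambda_{t,n}z_{t,n}-\nabla y_n\Big|_{s_0/j}\le e^{-jn}.$$
The bound on $y_n$ does not depend on $j$. Diagonalizing, we obtain $\lambda_t\in\mathbb K$ with $\max\|\lambda_t\|=1$, and $y$ with $\|y\|\le e$, such that $\sum\lambda_tz_t=\nabla y$ in the hull. ∎

## 3. Cohomological formalism over realizable varieties

### 3.1 Fréchet complexes computing rigid cohomology

**3.1.1.** We recall the definition of compactly supported rigid cohomology ([Be86], [Ts, §3], [LS, Chapters 6 and 8]). A *frame* for $X$ consists of an open immersion $X\subset\overline X$ and a closed immersion $\overline X\subset\mathfrak P$, where $\mathfrak P$ is proper over $\mathcal V$ and smooth around $X$. We only use morphisms of frames $(X',\overline X{}',\mathfrak P')\to(X,\overline X,\mathfrak P)$ for which $X'$ is the inverse image of $X$ in $\overline X{}'$.

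An isocrystal $E$ is realized as a vector bundle with connection on a smooth strict neighborhood $U$ of $]X[$ in $]\overline X[$. Put $U^0=U\,\cap\,]\overline X\smallsetminus X[$. Then $H^*_{\mathrm{rig},c}(X,E)$ is the de Rham cohomology of the pair $(U,U^0)$ with coefficients in $E$. Shrinking $U$ induces an isomorphism on it, and so does pullback by a morphism of frames over $\mathrm{id}_X$.

The standard strict neighborhoods have countable admissible affinoid coverings, as do tubes. Choose such a covering of $U$ containing one of $U^0$. We define
$$C_c(X,E):=\ker\big(\check C(U,E\otimes\Omega^\bullet)\to\check C(U^0,E\otimes\Omega^\bullet)\big),$$
where $\check C$ denotes the total Čech complex. Its terms are countable products of Banach spaces, and its cohomology is $H^*_{\mathrm{rig},c}(X,E)$.

**3.1.2 (Independence).** Let $\mathbf D$ be the category obtained from complexes of Fréchet spaces by inverting the continuous quasi-isomorphisms. The object $C_c(X,E)$ of $\mathbf D$ is independent of the choices, up to canonical isomorphism.

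Indeed, refining the covering, shrinking $U$ and changing the frame all give *continuous* quasi-isomorphisms. Two refinement maps are continuously homotopic. Two frames are dominated by their product, with the closure of $X$ as compactification. Two morphisms to the same frame induce the same map in $\mathbf D$, since they factor through the two projections $\mathfrak P\times\mathfrak P\to\mathfrak P$, which have the diagonal as a common section.

For the same reasons, $C_c(X,E)$ is contravariant for proper morphisms.

**Definition 3.1.3.** We set $\mathbf H^i_c(X,E):=H^i\big(C_c(X,E)^\natural\big)$. This is well defined by 1.1.3 and 3.1.2.

**Lemma 3.1.4.**

1. *A short exact sequence of isocrystals gives a long exact sequence for $\mathbf H_c^*$.*
2. *For $Z\subset X$ closed, there is a long exact sequence*
$$\cdots\to\mathbf H_c^i(X\smallsetminus Z,E)\to\mathbf H^i_c(X,E)\to\mathbf H^i_c(Z,E)\to\mathbf H_c^{i+1}(X\smallsetminus Z,E)\to\cdots$$
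3. *In $\mathbf D$ we have $C_c(X_1\times X_2,E_1\boxtimes E_2)\cong C_c(X_1,E_1)\widehat\otimes C_c(X_2,E_2)$.*
4. *Let $K'/K$ be an extension of complete discretely valued fields, with residue field $k'$. Then $C_c(X_{k'},E_{K'})\cong C_c(X,E)\widehat\otimes K'$.*

*Proof.* 1) The sequence is exact on a small enough strict neighborhood, hence on sections over its affinoids. Apply 1.1.3.

2) Put $Y=Z\cup(\overline X\smallsetminus X)$ and $U^1=U\,\cap\,]Y[$. The pairs $(U,U^1)$, $(U,U^0)$ and $(U^1,U^0)$ compute the three cohomologies, the last one through the frame $(Z,Y,\mathfrak P)$. With nested coverings, their complexes form a short exact sequence. Apply 1.1.3.

3) Use the product frame and the strict neighborhood $U_1\times U_2$. The tubes of finitely many closed subsets form an admissible covering of the tube of their union. So $(U_1\times U_2)^0$ is admissibly covered by $U_1^0\times U_2$ and $U_1\times U_2^0$.

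Sections over a product of affinoids form a completed tensor product, and $\widehat\otimes$ commutes with countable products. The right-hand side is therefore a double Čech complex for this pair.

4) Extend the frame and the covering to $K'$. ∎

### 3.2 Smooth affine varieties

**3.2.1.** Let $X$ be smooth and affine of pure dimension $d$. Lift it to a smooth closed subscheme $\mathcal X\subset\mathbb A^N_{\mathcal V}$. Take for $\mathfrak P$ the completion of the projective closure of $\mathcal X$, and for $\overline X$ its special fiber.

The affinoids $U_\rho=\mathcal X_K^{\mathrm{an}}\cap\{|t_i|\le\rho\}$, for $\rho>1$, are cofinal among strict neighborhoods. We have $U_\rho^0=U_\rho\smallsetminus\,]X[$.

**Lemma 3.2.2.** *Let $f:X\to\mathbb A^d_k$ be finite étale, with $d\ge1$. Then $C_c(X,E)\cong\Omega^\bullet(M)[-d]$ in $\mathbf D$, where $M$ is attached by 2.2.1 to the connection $f_*E$.*

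*Proof.* The morphism $f$ lifts to a finite étale morphism of weak completions. For small $s_0>0$, this lift comes from a finite étale morphism $U\to B:=\operatorname{Sp}T_{s_0}$. Here $U$ is a strict neighborhood, and $]X[$ is the inverse image of the unit polydisc. So $C_c(X,E)$ is the complex of the pair $(B,B^0)$ with coefficients in $f_*E$, where $B^0=\bigcup_\nu\{|x_\nu|>1\}$.

Finite projective modules over $\bigcup_{s>0}T_s$ are free [Ke04, §6]. So $f_*E$ is free after decreasing $s_0$. The $x_\nu$ are étale coordinates on $X$, so the convergence of $E$ gives the convergence condition of 2.2.1.

For $I\subset\{1,\dots,d\}$, the space $B_I=\{x\in B:|x_\nu|>1\text{ for }\nu\in I\}$ is quasi-Stein. Hence the complex $\bigoplus_{\#I=\bullet}\Gamma(B_I,-)$ computes the coherent cohomology of the pair. Laurent expansions show that, for the structure sheaf, this complex is exact except in degree $d$, where the cokernel is $\mathcal H$. The projection onto this cokernel is the required continuous quasi-isomorphism. ∎

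**Definition 3.2.3.** In the situation of 3.2.1, the Monsky–Washnitzer complex $\varinjlim_\rho\Gamma(U_\rho,E\otimes\Omega^\bullet)$ computes $H^*_{\mathrm{rig}}(X,E)$. For a sequence $y$ in it, put
$$\|y\|=\inf_{\rho>1}\ \lim|y_n|_\rho^{1/n}.$$
Here $|\cdot|_\rho$ is a Banach norm on the sections over $U_\rho$, and is $\infty$ on other elements. We define $\mathbf H^*(X,E)$ as the cohomology of the separated completion of $\{\|y\|<\infty\}$.

### 3.3 Finiteness, Künneth formula and duality

**Theorem 3.3.1.** *Let $X$ be a variety and $E$ any isocrystal on $X$.*

1. *The spaces $\mathbf H_c^i(X,E)$ are finite dimensional over $\mathbb K$. They vanish unless $0\le i\le2\dim X$.*
2. *If $H^*_{\mathrm{rig},c}(X,E)$ is finite dimensional, then $H^i_{\mathrm{rig},c}(X,E)\otimes_K\mathbb K\xrightarrow{\sim}\mathbf H^i_c(X,E)$ for all $i$.*
3. *For a second pair $(X_1,E_1)$, we have*
$$\mathbf H^*_c(X,E)\otimes_{\mathbb K}\mathbf H_c^*(X_1,E_1)\xrightarrow{\sim}\mathbf H_c^*(X\times X_1,E\boxtimes E_1).$$
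4. *For $K'/K$ as in 3.1.4, we have $\mathbf H^i_c(X,E)\otimes_{\mathbb K}K'^{\,\natural}\xrightarrow{\sim}\mathbf H^i_c(X_{k'},E_{K'})$, where $K'^{\,\natural}$ is the hull of the field $K'$.*
5. *If $X$ is smooth and affine of pure dimension $d$, there are perfect pairings*
$$\mathbf H^{2d-i}(X,E^\vee)\times\mathbf H^i_c(X,E)\to\mathbb K .$$
*In particular, $\mathbf H^*(X,E)$ is finite dimensional, and $\mathbf H^i_c(X,E)=0$ for $i<d$.*

*Proof.* 1) We argue by induction on $\dim X$, for all $K$ at once. The complex $C_c(X,E)$ depends only on $X_{\mathrm{red}}$. A finite extension of $K$ replaces it by a finite sum of copies of itself. So we may suppose that $X$ is geometrically reduced. If $\dim X=0$, the complex is a finite dimensional space in degree $0$.

In general, the smooth locus is dense. By [Ke05], it is covered by affine open subsets that are finite étale over affine spaces. Hence some dense open subset of $X$ is a disjoint union of such varieties. The assertion holds for each of them by 3.2.2 and 2.2.3. It holds for the complement by induction. We conclude by 3.1.4.2.

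2) This is 1.1.3.3.

3), 4) By 1), the complex $C_c(X,E)$ is finite. Combine 1.2.4 with 3.1.4.3 and 3.1.4.4.

5) We use Serre duality for smooth affinoid dagger spaces [GK, §4, Theorem 4.4]. For a vector bundle $\mathcal F$, it says that $H^q_{]X[}(U_\rho,\mathcal F)$ vanishes for $q\ne d$. For $q=d$ this is a Fréchet space, whose strong dual is the compact inductive limit $\varinjlim_\rho\Gamma(U_\rho,\mathcal F^\vee\otimes\Omega^d)$. The trace which defines the pairing vanishes on exact forms.

Truncation in the Čech direction therefore identifies $C_c(X,E)$ in $\mathbf D$ with
$$C=H^d_{]X[}(U_\rho,E\otimes\Omega^\bullet)[-d].$$
The dual $C'$ is the Monsky–Washnitzer complex of $E^\vee$, shifted by $2d$.

A subset of a term of $C'$ is equicontinuous exactly when it is bounded over some $U_\rho$. So the seminorms of 1.2.1 and 3.2.3 agree, and the assertion follows from 1.2.4. ∎

**Corollary 3.3.2.** *Let $E$ be an isocrystal of rank $r$ on $\mathbb A^d_k$, and let $b\ge1$ satisfy (2.2.2.1). Then*
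$$\sum_i\dim\mathbf H^i_c(\mathbb A^d_k,E)\le r\,(2eb)^d .$$
*The same bound holds for $H^*_{\mathrm{rig},c}$ whenever it is finite dimensional, for instance when $E$ has a Frobenius structure* [Ke06].

*Proof.* Sum the bounds of 2.2.3, use $d^d/d!\le e^d$, and apply 3.3.1.2. ∎

## 4. The Euler–Poincaré formula over curves

### 4.1 The index of a sequence of operators

**4.1.1.** In this subsection the seminorms $|\cdot|_j$ are assumed to be norms. A moderate sequence $S$ is *smoothing* if there is $j_0$ with the following two properties:

- for almost all $n$, the norms $|S_n|_{j_0,j}$ are finite for every $j$;
- $\sup_j\lim|S_n|_{j_0,j}^{1/n}<\infty$.

Smoothing sequences are stable under sums, and under composition with moderate sequences on either side. Moderate sequences with finite dimensional source or target are smoothing. A single operator is regarded as a constant sequence.

**Lemma 4.1.2.** *Let $L$ be a moderate sequence of endomorphisms of $F$ such that $L^\natural$ is Fredholm.*

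1. *If $\|L_1-L\|$ is small enough, then $L_1^\natural$ is Fredholm with the same index.*
2. *Suppose that $L$ is invertible modulo smoothing sequences, and that each term of $L$ is Fredholm of index $\chi$. Then $\operatorname{ind}L^\natural=\chi$.*

*Proof.* Let $a$ and $c$ be the dimensions of the kernel and cokernel of $L^\natural$. By Hahn–Banach, moderate sequences of linear forms separate the points of $F^\natural$. So we can choose a moderate $\varphi:F\to K^a$ which is bijective on $\ker L^\natural$. Choose also a moderate $w:K^c\to F$ which spans a complement of the image. Set
$$\widetilde L:F\oplus K^c\to F\oplus K^a,\qquad(z,\lambda)\mapsto(Lz+w\lambda,\ \varphi z).$$
Then $\widetilde L^\natural$ is an isomorphism of Banach spaces. It remains one after a small perturbation, which proves 1).

Under the hypotheses of 2), each $\widetilde L_n$ has index $\chi+c-a$. So it suffices to show that $\widetilde L_n$ is bijective for almost all $n$. There is a moderate $R$ such that $S=1-R\widetilde L$ and $S'=1-\widetilde LR$ are smoothing, say with the same $j_0$.

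Suppose that $\widetilde L_n$ has a nonzero kernel for almost all $n$. Choose $z_n$ in it with $1/p\le|z_n|_{j_0}\le1$. Then $z=Sz$ has finite norm. It is therefore a nonzero element of $\ker\widetilde L^\natural$, which is impossible.

Suppose that $\widetilde L_n$ is not surjective for almost all $n$. Its image is closed, so it is killed by a continuous form $\psi_n\ne0$. Since $\psi_n=\psi_nS'_n$, we may normalize so that $1/p\le|\psi_n|_{j_0}\le1$. Choose $y_n$ with $|y_n|_{j_0}\le1$ and $|\psi_n(y_n)|\ge p^{-3}$. Then $S'y$ has finite norm, and $\psi(S'y)\ne0$ in $\mathbb K$. So $S'y$ is not in the image of $\widetilde L^\natural$, which is again impossible. ∎

### 4.2 The local index

**4.2.1.** Let $\mathcal R$ be the ring of functions on an annulus $\rho_0<|u|<1$, with its Gauss norms $|\cdot|_\rho$. Let $\mathcal A$ be the Fréchet space of functions on the open unit disc, and let $\Pi:\mathcal R\to\mathcal A$ delete the negative powers. Bounded subsets of $\mathcal A$ are compactoid, so a smoothing operator on $\mathcal A^r$ is compact.

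Let $f$ be an endomorphism of $\mathcal R^r$ which is bounded for each $|\cdot|_\rho$. We put $T(f)=\Pi f|_{\mathcal A^r}$. On series in negative powers of $u$, the Gauss norms decrease with $\rho$. Hence, for $\rho\ge\rho_1>\rho_0$,
$$|(T(fg)-T(f)T(g))z|_\rho=|\Pi f(1-\Pi)gz|_\rho\le|f|_\rho\,|g|_{\rho_1}\,|z|_{\rho_1}. \tag{4.2.1.1}$$
So $T$ is multiplicative modulo smoothing operators.

**4.2.2.** Let $N$ be a solvable differential module over the Robba ring, and let $\theta$ be the action of $u\,d/du$. Its irregularity $\operatorname{Irr}N\ge0$ is the sum of its $p$-adic slopes, counted with multiplicity. We use three known results. None of them involves exponents.

(a) For $\rho_0$ close to $1$, there is a decomposition $N=N_0\oplus N_+$ into free differential modules over $\mathcal R$. The module $N_0$ satisfies the Robba condition, and $N_+$ has positive slopes ([CM3, §6], [CM4], [Ke10, §12.6]).

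(b) In any basis of $N_+$, the operator $T(\theta)$ is Fredholm of index $\operatorname{Irr}N$ ([CM3, §8], [CM4]; see also [PP]).

(c) If $N_0$ has rank $r_0$, the operators $\binom\theta l=u^l(d/du)^l/l!$ on $N_0$ satisfy $\big|\binom\theta l\big|_\rho\le C_\rho(l+1)^{r_0-1}$ (Dwork–Robba [DR]).

We identify $N$ with $\mathcal R^r$ by a basis adapted to (a).

**Proposition 4.2.3.** *Let $L$ be an endomorphism of $\mathcal A^r$ which differs from $T(\theta)$ by a smoothing operator. If $L^\natural$ is Fredholm, its index is $\operatorname{Irr}N$.*

*Proof.* Indices are unchanged by finite extensions of $K$. So we may suppose that $K$ contains $\sqrt p$.

1) A locally analytic function $g:\mathbb Z_p\to K$ has a Mahler series $\sum a_l\binom zl$ whose coefficients decay geometrically. By (c), the series $g(\theta)=\sum a_l\binom\theta l$ defines an operator on $N_0$, bounded for each $|\cdot|_\rho$. By continuity, $g\mapsto g(\theta)$ is multiplicative.

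Suppose that $g$ has no zero. Then $T(g(\theta))$ is Fredholm, by (4.2.1.1). For each $q\ge1$, the function $g$ has a locally analytic $q$-th root over a finite extension of $K$. So the index of $T(g(\theta))$ is divisible by every $q$, and is therefore zero.

2) Let $\lambda=p^m\sqrt p$. The Mahler coefficients of $(z+\lambda)^{-1}$ are
$$a_l=\frac{(-1)^l\,l!}{\lambda(\lambda+1)\cdots(\lambda+l)} .$$
The ratio $|i|/|\lambda+i|$ is at most $1$, and is at most $p^{-1/2}$ when $p^{m+1}$ divides $i$. So $|a_l|\le|\lambda|^{-1}p^{-\lfloor l/p^{m+1}\rfloor/2}$. Together with (c), this gives on $N_0$
$$|(\theta+\lambda)^{-1}|_\rho\le C'_\rho\,p^{r_0m}, \tag{4.2.3.1}$$
with $C'_\rho$ independent of $m$.

3) Let $e_0$ be the projector of $\mathcal A^r$ onto the coordinates of $N_0$. Put $\lambda_n=p^{cn}\sqrt p$ and $L_n=L+\lambda_ne_0$, where $c$ is a positive integer. We have $\|\lambda\|=p^{-c}$. By 4.1.2.1, for $c$ large the sequence $(L_n)$ induces a Fredholm operator with the same index as $L^\natural$.

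By 1) and (b), each $L_n$ is Fredholm of index $\operatorname{Irr}N$. The sequence $(L_n)$ is also invertible modulo smoothing sequences. On the coordinates of $N_+$, this follows from (b). On those of $N_0$, an inverse is $T((\theta+\lambda_n)^{-1})$, by (4.2.3.1) and (4.2.1.1). We conclude by 4.1.2.2. ∎

### 4.3 The global formula

**Theorem 4.3.1.** *Let $\overline X$ be a smooth, projective, geometrically connected curve of genus $g$. Let $X$ be the complement of a nonempty finite set $D$ of rational points. For every isocrystal $E$ of rank $r$ on $X$,*
$$\sum_i(-1)^i\dim_{\mathbb K}\mathbf H^i_c(X,E)=r\,(2-2g-\#D)-\sum_{x\in D}\operatorname{Irr}_x(E).$$

*Proof.* Lift $\overline X$ and $D$ over $\mathcal V$, and choose a coordinate $u$ on the residue disc of each point of $D$. Let $U$ be the complement of the discs $|u|\le\rho_0$. Then $U^0$ is a union of annuli. On each annulus, choose a basis of $E$ as in 4.2.2. Both $U$ and $U^0$ are quasi-Stein. Put
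$$F^i=\Gamma(U^0,E\otimes\Omega^i)/\Gamma(U,E\otimes\Omega^i).$$
The chosen bases, and their products with $du/u$, define maps $\iota^i:\mathcal A^{r\#D}\to F^i$.

Use these bases to glue $E|_U$ to trivial bundles on the residue discs. This gives a vector bundle $\overline E$ on the lifted projective curve. By Mayer–Vietoris, the kernel and cokernel of $\iota^0$ are $H^0(\overline E)$ and $H^1(\overline E)$. Those of $\iota^1$ are the cohomology groups of $\overline E\otimes\Omega^1(D)$.

The Mayer–Vietoris maps are thus Fredholm. It follows that $\Gamma(U,E\otimes\Omega^i)$ is closed in $\Gamma(U^0,E\otimes\Omega^i)$. Hence the $F^i$ are Fréchet spaces, and $C_c(X,E)$ is isomorphic in $\mathbf D$ to the complex $\nabla:F^0\to F^1$, placed in degrees $1$ and $2$. By Riemann–Roch,
$$\operatorname{ind}\iota^0-\operatorname{ind}\iota^1=r(2-2g-\#D).$$

Let $\tau$ be a continuous inverse of $\iota^1$ modulo operators of finite rank, and put $L=\tau\nabla\iota^0$. The difference $\nabla\iota^0-\iota^1T(\theta)$ is induced by $(1-\Pi)\theta$. This operator is bounded from a single norm on $\mathcal A^{r\#D}$ to every norm on $\mathcal R^{r\#D}$. Hence $L-T(\theta)$ is smoothing.

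By 3.3.1 and 1.1.3, the operator $L^\natural$ is Fredholm. Applying 4.2.3 to the sum of the local modules gives
$$\sum_x\operatorname{Irr}_x(E)=\operatorname{ind}\nabla^\natural+\operatorname{ind}\iota^0-\operatorname{ind}\iota^1 .$$
The Euler characteristic is $-\operatorname{ind}\nabla^\natural$, and the formula follows. ∎

**Example 4.3.2.** Let $E_\alpha$ be the Kummer isocrystal on $\mathbb G_m$, with $\alpha\in\mathbb Z_p$. Here $F^0=F^1$ is the space of sequences $(c_j)_{j\in\mathbb Z}$ of subexponential growth, and $\nabla$ multiplies $c_j$ by $j+\alpha$.

Suppose that $\alpha$ is Liouville, that is, $\alpha\notin\mathbb Z$ and $\liminf_{|j|\to\infty}|j+\alpha|_p^{1/|j|}<1$. Then the image of $\nabla$ is dense and not closed, so $H^2_{\mathrm{rig},c}$ is infinite dimensional.

In the hull, the coefficients of the $n$-th term with $|j|>n^2$ are negligible. Among the other indices, at most one satisfies $|j+\alpha|_p<1/2n^2$. Therefore $\mathbf H^1_c$ and $\mathbf H^2_c$ both have dimension $1$ if there are integers $j_n$ with
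$$\lim|j_n|/n<\infty\qquad\text{and}\qquad\lim|j_n+\alpha|_p^{1/n}=0 .$$
Otherwise both are zero. This condition can depend on $\mathcal U$, but the Euler characteristic is always $0$.

**Remark 4.3.3.** For $\alpha$ Liouville, $H^1_{\mathrm{rig}}(\mathbb G_m,E_\alpha)\neq0$. So there is a non-split extension $0\to E_\alpha\to E\to\mathcal O\to0$. We have $H^0_{\mathrm{rig}}(E)=0$, while $H^1_{\mathrm{rig}}(E)$ maps continuously onto $H^1_{\mathrm{rig}}(\mathcal O)=K$.

The separated quotient of rigid cohomology therefore has Euler characteristic $0$ for $E_\alpha$ and for $\mathcal O$, but not for $E$. It satisfies neither 3.1.4.1 nor 4.3.1.
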